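\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}

\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Jac{Jac}
\DeclareMathOperator\Pois{Pois}
\DeclareMathOperator\Spec{Spec}
\newcommand\kk{\Bbbk}
\newcommand\CC{\mathbb C}
\newcommand\FF{\mathbb F}
\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\Fbar{\overline{\FF}_p}
\newcommand\inv{^{-1}}

\begin{document}

\title[Poisson algebras that are not semiclassical limits]
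{Log-ozone bases and polynomial Poisson algebras that are not semiclassical limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kontsevich proved that every complex polynomial Poisson bracket has a formal quantization, and that a bracket of degree at most two is the semiclassical limit of a finitely generated algebra. He predicted that his semi-formal quantizations do not exist for generic brackets of higher degree.

We give a cubic bracket in four variables and a quartic bracket in three variables that are not semiclassical limits of any finitely generated $\CC[[\hbar]]$-algebra, even birationally. The same holds for a very general member of every irreducible family containing one of them. For all $(n,d)\neq(3,3)$, this decides whether every bracket of degree at most $d$ in $n$ variables is such a limit. The proof applies the log-ozone derivations of Chan, Gaddis, Won, and Zhang after reduction modulo a prime.
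\end{abstract}

\subjclass[2020]{17B63, 16S80, 53D55, 16W25}
\keywords{Polynomial Poisson algebra, semiclassical limit, semi-formal quantization, log-ozone derivation}

\maketitle

\section*{Introduction}

Our results concern algebras over $\CC$. Their proofs pass through a field $\kk$ of characteristic $p>0$.

Let $(c_{ij})$ be a skew-symmetric complex matrix. The relations
\[ x_ix_j=(1+\hbar c_{ij})x_jx_i \qquad (i<j)\]
define a family of skew polynomial rings whose semiclassical limit is the polynomial ring with bracket $\{x_i,x_j\}=c_{ij}x_ix_j$. Like the other families that occur in ring theory, this one is finitely generated as an algebra, without any completion.

\begin{definition}\label{def.limit}
A complex Poisson algebra $A$ is an \emph{affine semiclassical limit} if there are a finitely generated, torsion-free $\CC[[\hbar]]$-algebra $B$ and an integer $\ell\geq1$ such that $[B,B]\subseteq\hbar^\ell B$ and $A\cong B/\hbar B$, with the bracket induced by $\hbar^{-\ell}[-,-]$.

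A complex polynomial Poisson algebra, or its bracket, is \emph{purely formal} if its Poisson field of fractions is not isomorphic over $\CC$ to that of any domain which is an affine semiclassical limit.
\end{definition}

The usual case is $\ell=1$. By flat base change, the definition covers families over $\CC[\hbar]$, over $\CC[q^{\pm1}]$ with $\hbar=q-1$, and over the ring of convergent power series. We impose no filtration, chain condition, or growth condition on $B$.

Every polynomial Poisson algebra $P$ has a formal quantization $P[[\hbar]]$ by \cite{Ko03}, but that algebra is only topologically finitely generated. In \cite{Ko01}, Kontsevich raised the problem of replacing formal deformations by actual ones. We consider it in the following form.

\begin{question}\label{que.main}
Is every complex polynomial Poisson algebra an affine semiclassical limit?
\end{question}

Kontsevich works with \emph{semi-formal} deformations, which carry a filtration by free modules of finite rank and are finitely generated by Nakayama's lemma. He constructs them for all brackets of degree at most two, and predicts that they do not exist for generic brackets with terms of degree three or more \cite[\S2.5]{Ko01}. A filtration imposes a visible constraint, since the bracket must respect it. That constraint does not bear on Question \ref{que.main}. For instance, all brackets in two variables are affine semiclassical limits, whatever their degree (Lemma \ref{lem.positive}). Further constructions of non-formal quantizations appear in \cite{BS,CO,GL}. In the other direction, some singular Poisson algebras have no formal quantization \cite{Ma}, and nonzero Poisson structures on abelian varieties have no semi-formal one \cite{Ko01}. We know of no earlier counterexample to Question \ref{que.main}, even with polynomial algebras replaced by smooth affine algebras.

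Our first theorem answers the question negatively.

\begin{thmintro}[Theorem \ref{thm.examples}]\label{thmA}
Let $\lambda\in\CC$ and put $(\lambda_1,\lambda_2)=(1,\lambda)$. Consider $\CC[x_1,x_2,y,z]$ with
\[ \{x_i,y\}=\lambda_ix_iy,\qquad \{x_i,z\}=\lambda_ix_iyz,\qquad \{x_1,x_2\}=\{y,z\}=0,\]
and $\CC[x_1,x_2,z]$ with
\[ \{x_i,z\}=\lambda_ix_iz^2(1-z),\qquad \{x_1,x_2\}=0.\]
Each of these Poisson algebras is purely formal if and only if $\lambda\notin\QQ$.
\end{thmintro}

Let $\Pois(n,d)$ be the affine algebraic set of Poisson brackets on $\CC[x_1,\dots,x_n]$ with $\deg\{x_i,x_j\}\leq d$ for all $i,j$. A property holds for a \emph{very general} point of an irreducible variety if it holds outside a countable union of proper closed subsets. Part (2) below proves Kontsevich's prediction on an irreducible component of $\Pois(n,d)$, in a form that is birational and involves no filtration. The case $d\leq2$ of part (1) is his theorem.

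\begin{thmintro}[Theorem \ref{thm.range}]\label{thmB}
\leavevmode
\begin{enumerate}
\item If $n\leq2$ or $d\leq2$, then every member of $\Pois(n,d)$ is an affine semiclassical limit.
\item If $n,d\geq3$ and $(n,d)\neq(3,3)$, then $\Pois(n,d)$ has an irreducible component whose very general member is purely formal.
\end{enumerate}
\end{thmintro}

We do not decide the case $(n,d)=(3,3)$. In three variables our method also applies to two familiar families.

\begin{thmintro}[Theorem \ref{thm.families}]\label{thmC}
Consider brackets on $\CC[x_1,x_2,x_3]$.
\begin{enumerate}
\item Fix a skew-symmetric matrix $(c_{ij})$ and $d\geq2$. For very general $G$ of degree $d$, the bracket $\{x_i,x_j\}=c_{ij}Gx_ix_j$ is purely formal if and only if the $c_{ij}$ span a $\QQ$-vector space of dimension at least two.
\item Fix $\lambda_1,\dots,\lambda_m\in\CC$ spanning a $\QQ$-vector space of dimension at least two, and positive integers $d_1,\dots,d_m$ with sum at least five. For very general $f_i$ of degrees $d_i$, the logarithmic bracket
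\[ \{a,b\}=f_1\cdots f_m\sum_{i=1}^m\lambda_if_i\inv\Jac(f_i,a,b)\]
is purely formal.
\end{enumerate}
\end{thmintro}

The main idea comes from Chan, Gaddis, Won, and Zhang \cite{CGWZ}. In characteristic $p$, they attach a \emph{log-ozone derivation} to each regular Poisson normal element, and these derivations form a group killed by $p$. For a graded polynomial Poisson algebra whose group is diagonalizable, of order equal to the rank over the center, they split the field of fractions into rank one eigenspaces and deduce that the bracket is skew-symmetric \cite[Theorem 2.12]{CGWZ}. We use the same decomposition for Poisson fields, where the eigenvalues are central but need not be constant. In a quantization, a log-ozone derivation becomes the leading term of a conjugation, and the $p$th power of that conjugation is no longer trivial. This forces a differential equation on the eigenvalues.

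Section \ref{sec1} collects preliminaries and the positive results. In Section \ref{sec2} we derive the differential equation (Theorem \ref{thm.obstruction}) and show that its failure persists when the bracket is deformed. Section \ref{sec3} passes from $\CC[[\hbar]]$ to positive characteristic. Reduction modulo $p$ is an established tool for quantized algebras \cite{BKK,Ts}. Here it cannot be applied directly, because the relations of $B$ may involve series such as $e^\hbar$. Theorems \ref{thmA}, \ref{thmB}, and \ref{thmC} are proved in Section \ref{sec4}, and Section \ref{sec5} contains further examples and questions.

\section{Background and basic results}\label{sec1}

Let $K$ be a field of characteristic $p$. Elements $x_1,\dots,x_n$ form a \emph{$p$-basis} of $K$ if the monomials $x^a$ with $0\leq a_i<p$ form a basis of $K$ over $K^p$. In that case they also form a $p$-basis of every separable algebraic extension of $K$. Derivations and Poisson brackets extend uniquely to such extensions, and $K^p$ is always Poisson central. In an associative ring of characteristic $p$ we have $\ad(F^p)=\ad(F)^p$.

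\subsection{Quantizations}

\begin{definition}\label{def.quant}
Let $A$ be a Poisson $\kk$-algebra and let $1\leq\ell<N$. A \emph{quantization of $A$ modulo $\hbar^N$, of level $\ell$}, is a $\kk[\hbar]/(\hbar^N)$-algebra $Q$ with an identification $Q/\hbar Q=A$, written $F\mapsto\bar F$, such that
\begin{enumerate}
\item multiplication by $\hbar^j$ induces a bijection $A\to\hbar^jQ/\hbar^{j+1}Q$ for $j<N$, and
\item $[F,G]\equiv\hbar^\ell\{\bar F,\bar G\}\pmod{\hbar^{\ell+1}}$ for all $F,G\in Q$.
\end{enumerate}
We call $A$ \emph{quantizable} if, for some $\ell$, such a $Q$ exists for every $N>\ell$.
\end{definition}

As in (2), for $a\in A$ we regard $\hbar^ja$ as an element of $Q/\hbar^{j+1}Q$.

\begin{lemma}\label{lem.extend}
Let $A$ be a quantizable Poisson algebra over a field of characteristic $p$.
\begin{enumerate}
\item Every localization of $A$ is quantizable.
\item Suppose that $A=K$ is a field and $K\subseteq K'$ is an extension of Poisson fields. If some $p$-basis of $K$ is a $p$-basis of $K'$, then $K'$ is quantizable.
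\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be a quantization modulo $\hbar^N$, and let $q\geq N$ be a power of $p$. For $F\in Q$ we have $\ad(F^q)=\ad(F)^q=0$, so $F^q$ is central.

(1) Lift the elements to be inverted, and invert the $q$th powers of the lifts. Central localization is exact, so the result is a quantization.

(2) The image in $K$ of the center $Z(Q)$ contains $K^q$. The $q$th power map of $Z(Q)$ is a ring homomorphism which kills $Z(Q)\cap\hbar Q$. It therefore induces a homomorphism $K^q\to Z(Q)$ that lifts the $q$th power map. Thus the inclusion $K^{q^2}\subseteq K$ lifts to a homomorphism $K^{q^2}\to Z(Q)$. The hypothesis gives $K'=K\otimes_{K^{q^2}}K'^{q^2}$, and the bracket of $K'$ is bilinear over $K'^{q^2}$. Hence $Q\otimes_{K^{q^2}}K'^{q^2}$ is a quantization of $K'$.
\end{proof}

\subsection{Some affine semiclassical limits}
The following constructions are standard.

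\begin{lemma}\label{lem.positive}
The following are affine semiclassical limits.
\begin{enumerate}
\item Every member of $\Pois(n,2)$.
\item The algebras $S[u,v]$ and $S[u^{\pm1},v^{\pm1}]$ with any $S$-bilinear bracket, where $S$ is a finitely generated commutative $\CC$-algebra.
\item The algebra $S[x]$ with $\{S,S\}=0$ and $\{x,s\}=xW(s)$ for $s\in S$, where $W$ is a derivation of $S=\CC[y_1,\dots,y_m]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \cite[\S\S2.1--2.4]{Ko01}, Kontsevich's product preserves $\CC[[\hbar]][x_1,\dots,x_n]$ and its filtration by degree. By Nakayama's lemma, the $x_i$ generate the resulting algebra.

(2) Call the algebra $A$, and put $f=\{u,v\}$. We construct an associative $S[[\hbar]]$-bilinear product $*$ on $A[[\hbar]]$ such that
\[ u*v-v*u=\hbar f_*,\]
where $f_*$ is obtained from $f$ by computing each monomial $u^iv^j$ with $*$. Suppose this has been done modulo $\hbar^N$. The Koszul resolution shows that the third Hochschild cohomology of $A$ over $S$ vanishes, so the product extends modulo $\hbar^{N+1}$. The two sides of the relation then differ by $\hbar^Ng$ for some $g\in A$. Subtracting the cocycle $\hbar^Ng\,\partial_u\otimes\partial_v$ from the product corrects this.

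Let $B$ be the $\CC[[\hbar]]$-subalgebra generated by $S$, $u$, and $v$, together with the inverses of $u$ and $v$ in the Laurent case. The relation shows that $B/\hbar B$ is commutative, so it is a quotient of $A$. The composite $A\to B/\hbar B\to A$ is the identity. Hence $B/\hbar B=A$.

(3) Take the Ore extension $B=\CC[[\hbar]][y_1,\dots,y_m][x;\sigma]$, where $\sigma$ is the endomorphism $y_i\mapsto y_i+\hbar W(y_i)$.
\end{proof}

\subsection{Specializations}

\begin{lemma}\label{lem.special}
Let $R\subset\CC$ be a finitely generated ring.
\begin{enumerate}
\item For every subring $R_1\subseteq R$ there is $0\neq\rho\in R_1$ such that each homomorphism from $R_1$ to an algebraically closed field which does not kill $\rho$ extends to $R$.
\item If $\theta\in R\setminus\QQ$, then there are a prime $p$ and a homomorphism $\phi:R\to\Fbar$ with $\phi(\theta)\notin\FF_p$. If $\theta$ is transcendental, then the degree of $\phi(\theta)$ over $\FF_p$ can be made arbitrarily large.
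\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \cite[Proposition 5.23]{AM}. For (2), apply it to $R_1=\ZZ[\theta]$. If $\theta$ is transcendental and $p$ is large, then only finitely many values of $\phi(\theta)$ are excluded. If $\theta$ is algebraic, then only finitely many primes are excluded. By the Chebotarev density theorem, there are infinitely many primes modulo which the minimal polynomial of $\theta$ does not split into linear factors.
\end{proof}

\section{Log-ozone bases}\label{sec2}

In this section $K$ is a Poisson field of characteristic $p$ with $[K:K^p]=p^n$. Every $u\in K^\times$ is Poisson normal, with log-ozone derivation
\[ \delta_u=u\inv\{u,-\}.\]
Our sign is opposite to that of \cite{CGWZ}.

\begin{definition}\label{def.basis}
Elements $u_1,\dots,u_n\in K^\times$ form a \emph{log-ozone basis} of $K$ if
\[ \{u_i,u_j\}=\gamma_{ij}^p\,u_iu_j\]
for a matrix $(\gamma_{ij})$ over $K$ whose rows are linearly independent over $\FF_p$. We then write $\delta_i=\delta_{u_i}$. For an alternating matrix $g=(g_{ij})$ over $K$, put
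\[ (\partial g)_{ijk}=\delta_i(g_{jk})+\delta_j(g_{ki})+\delta_k(g_{ij}).\]
The array $\partial\gamma$ is the \emph{obstruction} of the basis.
\end{definition}

The $\delta_i$ generate a group of order $p^n=[K:K^p]$. Part (1) of the next lemma is the analogue of the decomposition in the proof of \cite[Theorem 2.12]{CGWZ}.

\begin{lemma}\label{lem.koszul}
Let $u_1,\dots,u_n$ be a log-ozone basis. For $a\in\FF_p^n$ put $K_a=K^pu^a$.
\begin{enumerate}
\item We have $K=\bigoplus_aK_a$, and $\delta_i$ acts on $K_a$ by $\chi_i(a)=\sum_j\gamma_{ij}^pa_j\in K^p$. In particular, $K^p\cap\sum_i\delta_i(K)=0$.
\item If $g$ is alternating and $\partial g=0$, then there are $b_1,\dots,b_n\in K$ such that $g_{ij}-\delta_i(b_j)+\delta_j(b_i)\in K^p$ for all $i,j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The eigenvalues are given by the Leibniz rule. The map $a\mapsto(\chi_i(a))_i$ is injective by hypothesis, so the sum of the $K_a$ is direct. It equals $K$ by a dimension count. Finally, each $\delta_i(K)$ lies in $\bigoplus_{a\neq0}K_a$.

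(2) By (1) we may assume that all $g_{ij}$ lie in a single $K_a$, and that $a\neq0$. Choose $k$ with $\chi_k(a)\neq0$ and put $b_j=g_{kj}/\chi_k(a)$. The equation $(\partial g)_{kij}=0$ then reads $g_{ij}=\delta_i(b_j)-\delta_j(b_i)$.
\end{proof}

\subsection{The obstruction to quantization}
Bezrukavnikov and Kaledin \cite{BK} showed that, in general, $p$th powers cannot be lifted to central elements of a quantization, and they classified a class of quantizations in which they can. We need a statement about arbitrary quantizations.

\begin{theorem}\label{thm.obstruction}
If $K$ is quantizable, then $\partial\gamma=0$ for every log-ozone basis of $K$.
\end{theorem}

\begin{proof}
Let $Q$ be a quantization of level $\ell$ modulo $\hbar^{\ell p+\ell+1}$. Choose lifts $U_i\in Q$ of the $u_i$. They are units. Conjugation $\sigma_i=U_i(-)U_i\inv$ satisfies
\begin{equation}\label{eq.conj}
\sigma_i(G)-G\equiv\hbar^\ell\delta_i(\bar G)\pmod{\hbar^{\ell+1}}\qquad(G\in Q).
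\end{equation}

Let $C$ be the additive subgroup of $Q$ generated by the elements $\hbar^jF^p$, where $j\geq0$ and $\bar F$ lies in one of the $K_a$. It does not depend on the lifts $U_i$. It maps onto $K^p$, and $[C,Q]\subseteq\hbar^{\ell p}Q$. For $Z\in C$ with $\bar Z=f^p$ we have
\begin{equation}\label{eq.power}
\sigma_i(Z)-Z\equiv\hbar^{\ell p}\,\delta_i(f)^p\pmod{\hbar^{\ell p+1}}.
\end{equation}
Indeed, both sides are additive in $Z$ and vanish on $\hbar C$, so we may take $Z=F^p$ with $\bar F=f\in K_a$. The derivation $H=\{f,-\}$ satisfies $H(u_i)=-\chi_i(a)fu_i$ and kills $\chi_i(a)f$. Hence $H^p(u_i)=-\delta_i(f)^pu_i$. Now \eqref{eq.power} follows from
\[ \sigma_i(F^p)-F^p=-\ad(F)^p(U_i)\,U_i\inv.\]

For $i<j$, define $q_{ij}$ by $U_iU_j=q_{ij}U_jU_i$. Call the lifts \emph{$m$-normal} if
\[ q_{ij}=1+\hbar^\ell Z_{ij}+\hbar^mG_{ij},\qquad Z_{ij}\in C,\quad \bar Z_{ij}=\gamma_{ij}^p,\quad G_{ij}\in Q,\]
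for all $i<j$. In this case let $g$ be the alternating matrix with $g_{ij}=\bar G_{ij}$ for $i<j$. Any choice of lifts is $(\ell+1)$-normal, and $\ell+1\leq\ell p$.

\medskip\noindent
{\bf Claim 1:} Suppose the lifts are $m$-normal, where $\ell<m\leq\ell p$. If $m<\ell p$, then $\partial g=0$. If $m=\ell p$, then $(\partial g)_{ijk}+(\partial\gamma)_{ijk}^p=0$ for all $i,j,k$.

\noindent
{\bf Proof of Claim 1:} Let $i<j<k$. The two ways of reversing the word $U_iU_jU_k$ give
\begin{equation}\label{eq.hex}
q_{ij}\,\sigma_j(q_{ik})\,q_{jk}=\sigma_i(q_{jk})\,q_{ik}\,\sigma_k(q_{ij}).
\end{equation}
We compute modulo $\hbar^{m+\ell+1}$. The commutator of any two of the $q$'s lies in $\hbar^{\ell p+2\ell}Q+\hbar^{2m+\ell}Q$, so it vanishes. By \eqref{eq.conj} and \eqref{eq.power},
\[ \sigma_i(q_{jk})\equiv q_{jk}+\hbar^{\ell p+\ell}\delta_i(\gamma_{jk})^p+\hbar^{m+\ell}\delta_i(g_{jk}),\]
and similarly for the other two conjugates. The correction terms lie in $\hbar^{m+\ell}Q$, and each $q$ is congruent to $1$ modulo $\hbar$. Thus \eqref{eq.hex} reduces to
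\[ \hbar^{m+\ell}(\partial g)_{ijk}+\hbar^{\ell p+\ell}(\partial\gamma)_{ijk}^p\equiv0,\]
which proves the claim.

\medskip\noindent
{\bf Claim 2:} If $m$-normal lifts exist and $\ell<m<\ell p$, then $(m+1)$-normal lifts exist.

\noindent
{\bf Proof of Claim 2:} By Claim 1, we may choose $b_i$ as in Lemma \ref{lem.koszul}(2). Lift $b_i$ to $B_i\in Q$, put $w_i=1-\hbar^{m-\ell}B_i$, and replace $U_i$ by $w_iU_i$. Then $q_{ij}$ is replaced by
\[ q_{ij}'=w_i\,\sigma_i(w_j)\,q_{ij}\,\sigma_j(w_i)\inv w_j\inv.\]
Modulo $\hbar^{m+1}$ the elements $w_i,w_j,q_{ij}$ commute, because $2m-\ell>m$ and $m+\ell>m$. Moreover, $\sigma_i(w_j)\equiv w_j-\hbar^m\delta_i(b_j)$. Therefore
\[ q_{ij}'\equiv1+\hbar^\ell Z_{ij}+\hbar^m\big(g_{ij}-\delta_i(b_j)+\delta_j(b_i)\big)\pmod{\hbar^{m+1}}.\]
The coefficient of $\hbar^m$ lies in $K^p$. It lifts to $C$, so the last term can be absorbed into $\hbar^\ell Z_{ij}$. This proves the claim.

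\medskip
By Claim 2 there are $\ell p$-normal lifts. By Claim 1, $(\partial\gamma)_{ijk}^p$ lies in $K^p\cap\sum_i\delta_i(K)$, which is zero by Lemma \ref{lem.koszul}(1).
\end{proof}

\subsection{Deformations of log-ozone bases}

\begin{definition}\label{def.obstructed}
Let $\kk$ be algebraically closed of characteristic $p$. A Poisson bracket on $\kk[x_1,\dots,x_n]$ is \emph{obstructed} if some separable algebraic extension of $\kk(x_1,\dots,x_n)$ has a log-ozone basis with $\partial\gamma\neq0$.
\end{definition}

\begin{proposition}\label{pro.deform}
Let $\kk$ be algebraically closed of characteristic $p$, and let $\kk'$ be an algebraic closure of $\kk((t))$. Let $\pi$ be a $\kk[[t]]$-bilinear Poisson bracket on $\kk[[t]][x_1,\dots,x_n]$ whose reduction modulo $t$ is obstructed. Then $\kk'(x_1,\dots,x_n)$, with the bracket $\pi$, is not quantizable.
\end{proposition}

\begin{proof}
Let $L$ be a separable algebraic extension of $\kk(x_1,\dots,x_n)$ which has, for the reduced bracket, a log-ozone basis $u_1,\dots,u_n$ with nonzero obstruction. Put $K'=L((t))\otimes_{\kk((t))}\kk'$. Every finite extension of $\kk((t))$ has the form $\kk((s))$, and $K'$ is the union of the corresponding fields $L((s))$. Since $s^{1/p}\in\kk'$, the field $K'^p$ is the union of the fields $L^p((s))$. The $x_i$ form a $p$-basis of $L$, so they also form a $p$-basis of $K'$. Extend the derivations $\partial/\partial x_i$ coefficientwise. Then $\pi$ defines a Poisson bracket on $K'$ which preserves $L[[t]]$ and $L[[t^{1/p}]]$. By Lemma \ref{lem.extend}(2) and Theorem \ref{thm.obstruction}, it suffices to find a log-ozone basis of $K'$ with nonzero obstruction.

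Let $v_i\in L[[t]]$ be any lifts of the $u_i$, and put $c_{ij}=\{v_i,v_j\}/(v_iv_j)$. The Jacobi identity gives
\begin{equation}\label{eq.jacobi}
\delta_{v_i}(c_{jk})+\delta_{v_j}(c_{ki})+\delta_{v_k}(c_{ij})=0.
\end{equation}
Suppose that the coefficients of $1,t,\dots,t^{m-1}$ in every $c_{ij}$ lie in $L^p$. This holds for $m=1$. Let $g_{ij}$ be the coefficient of $t^m$. Since $L^p[[t]]$ is Poisson central, \eqref{eq.jacobi} gives $\partial g=0$ in $L$. Choose $b_i$ as in Lemma \ref{lem.koszul}(2), and replace $v_i$ by $(1-t^mb_i)v_i$. This preserves the lower coefficients and replaces $g_{ij}$ by $g_{ij}-\delta_i(b_j)+\delta_j(b_i)\in L^p$.

In the $t$-adic limit we obtain lifts $v_i$ with $c_{ij}\in L^p[[t]]$. The elements $c_{ij}^{1/p}$ lie in $L[[t^{1/p}]]$ and reduce to the $\gamma_{ij}$. Both the independence of the rows over $\FF_p$ and the nonvanishing of the obstruction hold modulo $t^{1/p}$, so they hold in $K'$.
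\end{proof}

\section{Reduction to positive characteristic}\label{sec3}

The coefficients of a complex power series need not lie in a finitely generated ring. The next lemma replaces a tuple of series by one whose coefficients do, while keeping all formal relations. It is in the spirit of Eisenstein's theorem on algebraic power series. The substitution in the proof is the one used for Tougeron's implicit function theorem \cite{To}.

\begin{lemma}\label{lem.arc}
Let $R_0\subset\CC$ be a finitely generated ring, let $c\geq1$, and let $e\in(\hbar\CC[[\hbar]])^m$. Put
\[ \mathfrak p=\{g\in R_0[[\epsilon_1,\dots,\epsilon_m]]: g(e)=0\}.\]
Then there are a finitely generated ring $R$ with $R_0\subseteq R\subset\CC$ and a tuple $e'\in(\hbar R[[\hbar]])^m$ such that $e'\equiv e\pmod{\hbar^c}$ and $g(e')=0$ for all $g\in\mathfrak p$.
\end{lemma}

\begin{proof}
Let $r$ be the dimension of the $\CC((\hbar))$-span of the gradients $\nabla g(e)$ for $g\in\mathfrak p$. Choose $f=(f_1,\dots,f_r)$ in $\mathfrak p$, and split the variables as $\epsilon=(\xi,\zeta)$, so that $\Delta=\det(\partial f/\partial\xi)$ does not vanish at $e$. If $r=0$, take $\Delta=1$. Let $b$ be the $\hbar$-adic order of $\Delta(e)$.

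Let $e^0=(\xi^0,\zeta^0)$ be the polynomial truncation of $e$ modulo $\hbar^{2b+c+1}$. Let $R$ be generated by $R_0$, the coefficients of $e^0$, and the inverse of the lowest coefficient of $\Delta(e^0)$. If $J=(\partial f/\partial\xi)(e^0)$, then $\hbar^bJ\inv$ has entries in $R[[\hbar]]$. With new tuples of variables $u$ and $s$, substitute
\[ \xi=\xi^0+\hbar^{b+c}u,\qquad \zeta=\zeta^0+\hbar^{2b+c}s.\]
In the Taylor expansion of $f$ at $e^0$, the constant term and all terms of degree at least two are divisible by $\hbar^{2b+c+1}$. Hence
\[ \hbar^{-b-c}J\inv f=u+\Lambda s+\hbar\Psi,\]
where $\Lambda$ is a matrix over $R[[\hbar]]$ and $\Psi$ is a vector over $R[[\hbar,u,s]]$. By the formal implicit function theorem, $f=0$ has a unique solution $u=\psi(\hbar,s)$ with entries in the ideal $(\hbar,s)$ of $R[[\hbar,s]]$. For $g\in R_0[[\epsilon]]$, let $g^*\in R[[\hbar,s]]$ be the result of these substitutions. The tuple $e$ corresponds to values $u_e,s_e$ with entries in $\hbar\CC[[\hbar]]$, and $u_e=\psi(\hbar,s_e)$ by uniqueness. Thus $g^*(\hbar,s_e)=g(e)$.

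We claim that $g^*=0$ for all $g\in\mathfrak p$. Put
\[ D_jg=\det\frac{\partial(f,g)}{\partial(\xi,\zeta_j)}.\]
The definition of $r$ gives $D_j(\mathfrak p)\subseteq\mathfrak p$. Since $f^*=0$, the chain rule gives
\begin{equation}\label{eq.chain}
\Delta^*\,\frac{\partial g^*}{\partial s_j}=\hbar^{2b+c}(D_jg)^*.
\end{equation}
Regard $\CC[[\hbar,s]]$ as the ring of power series in $s-s_e$ over $\CC[[\hbar]]$, and let $\nu$ be the order in $s-s_e$. Then $\nu(\hbar)=\nu(\Delta^*)=0$, while $\nu(g^*)\geq1$ for $g\in\mathfrak p$. If the claim fails, choose $g\in\mathfrak p$ with $\nu(g^*)$ finite and minimal. In characteristic zero, some $\partial g^*/\partial s_j$ has order $\nu(g^*)-1$. By \eqref{eq.chain}, so does $(D_jg)^*$, contrary to minimality.

The claim follows, and setting $s=0$ gives the required tuple $e'$.
\end{proof}

If the coefficients of a polynomial bracket $\pi$ lie in a ring $R$, and $\phi$ is a homomorphism defined on $R$, we write $\phi(\pi)$ for the bracket obtained by applying $\phi$ to the coefficients.

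\begin{proposition}\label{pro.reduce}
Let $\pi$ be a Poisson bracket on $\CC[x_1,\dots,x_n]$ with coefficients in a finitely generated ring $R_1\subset\CC$. Suppose that $\pi$ is not purely formal. Then there is $0\neq\rho\in R_1$ with the following property. If $\kk$ is algebraically closed of positive characteristic and $\phi:R_1\to\kk$ satisfies $\phi(\rho)\neq0$, then $\kk(x_1,\dots,x_n)$ with the bracket $\phi(\pi)$ is quantizable.
\end{proposition}

\begin{proof}
Let $B$ and $\ell$ be as in Definition \ref{def.limit}, where $A=B/\hbar B$ is a domain with Poisson field of fractions $\CC(x_1,\dots,x_n)$. Choose a finite ordered set $X$ of generators of $B$. It presents $A$ as a quotient of a commutative polynomial ring. Let $g_1,\dots,g_s\in\CC\langle X\rangle$ consist of the commutators of the generators and a monic Gr\"obner basis for this presentation, written in ordered monomials. Let $\mathcal M$ be the corresponding set of standard monomials, viewed as words. It is a basis of $A$. Since $B$ is torsion-free, it is also a topological $\CC[[\hbar]]$-basis of the $\hbar$-adic completion $\widehat B$.

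Let $R_0$ be generated by $R_1$ and the coefficients of the $g_j$. For each word $w$, fix an expression of $w$ in $R_0\langle X\rangle$ as a finite $R_0$-linear combination of elements of $\mathcal M$ and elements $w'g_jw''$, where $w',w''$ are words. For $w\in\mathcal M$ use the trivial expression. The $g_j$ map into $\hbar B$, and $X$ generates $B$. So there is a \emph{finite} set of words $v$ such that
\[ g_j=\sum_ve_{jv}\,v\quad\text{in $B$},\qquad e_{jv}\in\hbar\CC[[\hbar]].\]

Introduce a variable $\epsilon_{jv}$ for each $e_{jv}$. Starting from a word $w$, apply its fixed expression, replace each $g_j$ by $\sum_v\epsilon_{jv}v$, and repeat with the new words. Each repetition raises the degree in $\epsilon$ by one. We obtain series $\Gamma_w^m\in R_0[[\epsilon]]$, for $m\in\mathcal M$, such that
\[ w=\sum_{m\in\mathcal M}\Gamma_w^m(e)\,m\quad\text{in $\widehat B$}.\]
For fixed $w$, only finitely many $\Gamma_w^m$ are nonzero modulo a given power of the ideal $(\epsilon)$. Hence, for $m_1,\dots,m_4\in\mathcal M$, the sum
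\[ \sum_{m\in\mathcal M}\big(\Gamma_{m_1m_2}^m\Gamma_{mm_3}^{m_4}-\Gamma_{m_2m_3}^m\Gamma_{m_1m}^{m_4}\big)\]
converges in $R_0[[\epsilon]]$. It vanishes at $e$ because $\widehat B$ is associative.

Choose $R$ and $e'$ by Lemma \ref{lem.arc}, with $c=\ell+1$. For each $N>\ell$, the structure constants $\Gamma_{m_1m_2}^m(e')$ define an associative unital algebra $Q_N$ which is free over $R[\hbar]/(\hbar^N)$ with basis $\mathcal M$. These constants agree with those of $\widehat B$ modulo $\hbar^{\ell+1}$. Consequently the $R$-span $A_R$ of $\mathcal M$ is a Poisson subring of $A$, generated over $R$ by the image of $X$. Moreover, $Q_N\otimes_R\kk$ is a quantization of $A_R\otimes_R\kk$ for every homomorphism $R\to\kk$. These statements persist if $R$ is enlarged.

The algebras $A$ and $\CC[x_1,\dots,x_n]$ are birational, so $A[a\inv]=\CC[x_1,\dots,x_n][b\inv]$ for some nonzero $a\in A$ and some nonzero polynomial $b$. After adjoining finitely many complex numbers to $R$, we have
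\[ A_R[a\inv]=R[x_1,\dots,x_n][b\inv],\]
with $a\in A_R$ and $b\in R[x_1,\dots,x_n]$, and some coefficient of $b$ is a unit of $R$. For every homomorphism $R\to\kk$, the Poisson field $\kk(x_1,\dots,x_n)$ is then a localization of $A_R\otimes_R\kk$. It is quantizable by Lemma \ref{lem.extend}(1). Finally, choose $\rho$ by Lemma \ref{lem.special}(1).
\end{proof}

\begin{definition}\label{def.arith}
A Poisson bracket $\pi$ on $\CC[x_1,\dots,x_n]$ is \emph{arithmetically obstructed} if, for every finitely generated ring $R\subset\CC$ containing its coefficients, there are a prime $p$ and a homomorphism $\phi:R\to\Fbar$ such that $\phi(\pi)$ is obstructed.
\end{definition}

\begin{theorem}\label{thm.general}
Let $\mathcal V\subseteq\Pois(n,d)$ be an irreducible closed subset containing an arithmetically obstructed bracket $\pi_0$. Then a very general member of $\mathcal V$ is purely formal. In particular, $\pi_0$ is purely formal.
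\end{theorem}

\begin{proof}
Let $R_0$ be the ring generated by the coefficients of $\pi_0$. Let $\pi\in\mathcal V$ be such that every polynomial over $R_0$ which vanishes at $\pi$ vanishes on all of $\mathcal V$. This excludes only countably many proper closed subsets. Let $R_1$ be generated over $R_0$ by the coefficients of $\pi$. By the choice of $\pi$, there is an $R_0$-algebra homomorphism $\psi:R_1\to R_0$ with $\psi(\pi)=\pi_0$.

Suppose that $\pi$ is not purely formal, and take $\rho$ as in Proposition \ref{pro.reduce}. The $\ZZ$-torsion of the noetherian ring $R_1/(\rho)$ is killed by some integer $M\geq1$. If $p\nmid M$, then $\rho$ is a nonzerodivisor of $R_1/(p)$. Indeed, $\rho a=pb$ implies $b\in(\rho)$, and hence $a\in(p)$.

Choose a homomorphism $\phi_0:R_0[1/M]\to\kk=\Fbar$ such that $\phi_0(\pi_0)$ is obstructed. Then $\phi_0\psi$ defines a closed point of the $\kk$-scheme $\Spec(R_1\otimes_\ZZ\kk)$, which is of finite type. The open subset where $\rho\neq0$ is dense in this scheme. Therefore $\phi_0\psi$ lifts to a homomorphism
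\[ \phi:R_1\to\kk[[t]]\qquad\text{with }\phi(\rho)\neq0.\]
(If the point lies in the open subset, take the constant lift. Otherwise take a branch of an irreducible curve which passes through the point and meets the open subset.)

Let $\kk'$ be an algebraic closure of $\kk((t))$. The field $\kk'(x_1,\dots,x_n)$ with the bracket $\phi(\pi)$ is quantizable by Proposition \ref{pro.reduce}. This contradicts Proposition \ref{pro.deform}. For the last assertion, take $\mathcal V=\{\pi_0\}$.
\end{proof}

\section{Purely formal polynomial Poisson algebras}\label{sec4}

It remains to find arithmetically obstructed brackets. In characteristic $p$, put
\[ E(T)=\prod_{a=1}^{p-1}(T-a)^a.\]
Comparing residues gives $E'(T)/E(T)=1/(1-T^{p-1})$. We also note that $\mu_1^p\mu_2-\mu_2^p\mu_1\neq0$ whenever $\mu_1,\mu_2$ are linearly independent over $\FF_p$.

\subsection{Cubic brackets in four or more variables}

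\begin{proposition}\label{pro.cubic}
Let $r\geq2$ and $\lambda_i,\kappa_i\in\CC$. Define a Poisson bracket on $\CC[x_1,\dots,x_r,y,z]$ by
\[ \{x_i,y\}=\lambda_ix_iy,\qquad \{x_i,z\}=(\lambda_iy+\kappa_i)x_iz,\qquad \{x_i,x_j\}=\{y,z\}=0.\]
Suppose either that $r=2$ and $\lambda_1,\lambda_2$ are linearly independent over $\QQ$, or that $\lambda_i=\theta^{i-1}$ with $\theta$ transcendental. Then the bracket is arithmetically obstructed.
\end{proposition}

\begin{proof}
Put $W=y\partial_y+yz\partial_z$. Then $\delta_{x_i}=\lambda_iW+\kappa_iz\partial_z$. These derivations commute, which gives the Jacobi identity.

Let $R$ be a finitely generated ring containing the coefficients. Apply Lemma \ref{lem.special}(2) to $\lambda_2/\lambda_1\in R[\lambda_1\inv]$. We obtain a homomorphism $R\to\kk=\Fbar$ under which $\lambda_1,\dots,\lambda_r$ become linearly independent over $\FF_p$. We now work over $\kk$, and write $\lambda_i=\mu_i^p$ and $\kappa_i=\nu_i^p$.

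Let $L$ be the separable extension of $\kk(x_1,\dots,x_r,y,z)$ obtained by adjoining $\alpha$ with $\alpha^p-\alpha=y$. Then $W(\alpha)=-y=\alpha(1-\alpha^{p-1})$. Hence $u=zE(\alpha)$ satisfies
\[ W(u)=(y+\alpha)u=\alpha^pu.\]
The brackets among $x_1,\dots,x_r,y,u$ are therefore
\[ \{x_i,y\}=\mu_i^px_iy,\qquad \{x_i,u\}=(\mu_i\alpha+\nu_i)^px_iu,\qquad \{x_i,x_j\}=\{y,u\}=0.\]
Consider an $\FF_p$-linear relation among the rows of $\gamma$. The column of $y$ shows that no row of an $x_i$ occurs. The column of $x_1$ then shows that the relation is trivial, since $\mu_1\neq0$ and $\alpha\notin\kk$. Thus we have a log-ozone basis of $L$. The entry of its obstruction indexed by $x_1,x_2,u$ is
\[ \delta_{x_1}(\mu_2\alpha+\nu_2)-\delta_{x_2}(\mu_1\alpha+\nu_1)=-(\mu_1^p\mu_2-\mu_2^p\mu_1)\,y\neq0.\qedhere\]
\end{proof}

\subsection{Brackets in three variables}

\begin{proposition}\label{pro.quartic}
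Let $h=z^2(1-z)$ and $g\in\CC[z]$, and let $\lambda_1,\lambda_2\in\CC$ be linearly independent over $\QQ$. The Poisson bracket on $\CC[x_1,x_2,z]$ given by
\[ \{x_i,z\}=\lambda_ix_ih,\qquad \{x_1,x_2\}=x_1x_2g\]
is arithmetically obstructed.
\end{proposition}

\begin{proof}
The Jacobi identity is a direct check. As in the previous proof, we may work over $\kk=\Fbar$, with $\lambda_i=\mu_i^p$ linearly independent over $\FF_p$. Let $L_0$ be a separable closure of $\kk(z)$, and put $L=L_0(x_1,x_2)$. The bracket vanishes on $L_0$, and $\delta_{x_i}$ acts on $L_0$ as $\lambda_iW$, where $W=h\partial_z$.

Choose $\beta\in L_0$ with $\beta^{p-1}=z$. Then $W(\beta)=\beta^p(\beta^{p-1}-1)\neq0$, so $u_3=E(\beta)\inv$ satisfies $W(u_3)=\beta^pu_3$. In particular, $L_0=L_0^p(u_3)$.

Put $u_1=x_1$, $\delta=\delta_{x_1}$, and $c=\lambda_1\beta^p$. The derivation $\delta$ preserves $L_0x_2$. The derivation $\delta^p-c^{p-1}\delta$ kills $u_3$ and hence kills $L_0$. It therefore acts on $L_0x_2$ as multiplication by some $\tau\in L_0$. Since it commutes with $\delta$, we have $\delta(\tau)=0$, so $\tau\in L_0^p$. Thus the $L_0^p$-linear operator $\delta$ on $L_0x_2$ is annihilated by the separable polynomial
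\[ T^p-c^{p-1}T-\tau\in L_0^p[T].\]
The field $L_0^p$ is separably closed. So $\delta$ has an eigenvector $u_2\in L_0x_2$, with eigenvalue $\gamma_{12}^p$ for some $\gamma_{12}\in L_0$.

The elements $u_1,u_2,u_3$ satisfy the relations of Definition \ref{def.basis} with $\gamma_{13}=\mu_1\beta$ and $\gamma_{23}=\mu_2\beta$. The third column shows that an $\FF_p$-linear relation among the rows can involve only the third row, which is nonzero. Hence they form a log-ozone basis. On $L_0$ we have $\delta_1=\lambda_1W$, $\delta_2=\lambda_2W$, and $\delta_3=0$. Therefore
\[ (\partial\gamma)_{123}=(\mu_1^p\mu_2-\mu_2^p\mu_1)\,W(\beta)\neq0.\qedhere\]
\end{proof}

\subsection{Proofs of the main theorems}

\begin{theorem}\label{thm.examples}
Each of the two algebras in Theorem \ref{thmA} is purely formal if and only if $\lambda\notin\QQ$.
\end{theorem}

\begin{proof}
If $\lambda\notin\QQ$, apply Theorem \ref{thm.general} together with Propositions \ref{pro.cubic} and \ref{pro.quartic}.

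Suppose that $\lambda=b/a$ in lowest terms. Then $t=x_1^bx_2^{-a}$ is Poisson central. Choose a Laurent monomial $x$ in $x_1,x_2$ with $\CC(t,x)=\CC(x_1,x_2)$. Let $S$ be $\CC[t,y,z]$ in the first case and $\CC[t,z]$ in the second. Then $S[x]$ has the required Poisson field of fractions, and it is an affine semiclassical limit by Lemma \ref{lem.positive}(3).
\end{proof}

\begin{theorem}\label{thm.range}
If $n\leq2$ or $d\leq2$, then every member of $\Pois(n,d)$ is an affine semiclassical limit. If $n,d\geq3$ and $(n,d)\neq(3,3)$, then $\Pois(n,d)$ has an irreducible component whose very general member is purely formal.
\end{theorem}

\begin{proof}
The first assertion follows from Lemma \ref{lem.positive}(1,2). If $n\geq4$ and $d\geq3$, then Proposition \ref{pro.cubic} with $r=n-2$ gives an arithmetically obstructed point of $\Pois(n,d)$. If $n=3$ and $d\geq4$, then Proposition \ref{pro.quartic} with $g=0$ gives one. Apply Theorem \ref{thm.general} to any component through that point.
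\end{proof}

\begin{theorem}\label{thm.families}
Both assertions of Theorem \ref{thmC} hold.
\end{theorem}

\begin{proof}
Write $z=x_3$ and $h=z^2(1-z)$. A bracket in three variables corresponds to a $1$-form $\eta$ through $\{a,b\}\,dx_1\wedge dx_2\wedge dx_3=\eta\wedge da\wedge db$, and it is Poisson exactly when $\eta\wedge d\eta=0$. In both families $\eta$ is a multiple of a closed rational form, so the brackets are Poisson.

(1) Suppose that the $c_{ij}$ span a $\QQ$-vector space of dimension at least two. After permuting the variables, $c_{13}$ and $c_{23}$ are linearly independent over $\QQ$. The brackets with $\deg G\leq d$ form a linear space. The member with $G=z(1-z)$ is one of those in Proposition \ref{pro.quartic}, so Theorem \ref{thm.general} applies.

Otherwise $(c_{ij})$ is a scalar multiple of a skew-symmetric integer matrix of size three, whose kernel contains a primitive vector. After a monomial change of variables, the Laurent polynomial ring becomes $\CC[t^{\pm1}][u^{\pm1},v^{\pm1}]$ with $t$ Poisson central. It is an affine semiclassical limit by Lemma \ref{lem.positive}(2).

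(2) Renumber so that $\lambda_1,\lambda_2$ are linearly independent over $\QQ$. Let $\mathcal V$ be the closure of the set of brackets obtained from tuples $(f_i)$ with $\deg f_i\leq d_i$. It is irreducible, and a very general tuple gives a very general point of $\mathcal V$. Since $\sum d_i\geq5$, we can factor $h=h_1\cdots h_m$ in $\CC[z]$ so that
\[ f_1=x_1h_1,\qquad f_2=x_2h_2,\qquad f_i=h_i\quad(i\geq3)\]
satisfy $\deg f_i\leq d_i$. The corresponding bracket is
\[ \{x_1,z\}=-\lambda_2x_1h,\qquad \{x_2,z\}=\lambda_1x_2h,\qquad \{x_1,x_2\}=x_1x_2\sum_i\lambda_ih_i'\frac{h}{h_i}.\]
It is arithmetically obstructed by Proposition \ref{pro.quartic}, so Theorem \ref{thm.general} applies.
\end{proof}

\section{Comments, examples, and questions}\label{sec5}

The brackets in Theorem \ref{thmA} are degenerate and involve an irrational parameter. Two examples show that neither feature is necessary.

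\begin{example}
In Proposition \ref{pro.cubic}, take $r=2$, $(\lambda_1,\lambda_2)=(1,\sqrt2)$, and $(\kappa_1,\kappa_2)=(1,0)$. The Pfaffian of the bracket is a nonzero multiple of $x_1x_2yz$. So the bracket defines an algebraic symplectic structure on $(\CC^\times)^4$, and no affine variety birational to it as a Poisson variety is an affine semiclassical limit.
\end{example}

\begin{example}
Let $V=(x_1+x_2)\partial_{x_1}+x_1\partial_{x_2}$ and $W=y\partial_y+yz\partial_z$. The cubic bracket
\[ \{a,b\}=V(a)W(b)-W(a)V(b)\]
has integer coefficients. The eigenvalues of $V$ on $\CC x_1+\CC x_2$ are $(1\pm\sqrt5)/2$, which are linearly independent over $\QQ$. After diagonalizing $V$, Proposition \ref{pro.cubic} and Theorem \ref{thm.general} show that the bracket is purely formal.
\end{example}

\begin{remark}
In Theorem \ref{thm.general}, the countable union of closed subsets cannot be replaced by a single one. Each family in Theorem \ref{thmA} is a line, and its members that are not purely formal are exactly those with $\lambda\in\QQ$.
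\end{remark}

Theorem \ref{thmB} leaves one pair $(n,d)$ undecided, and it does not identify all components on which its conclusion holds.

\begin{question}
Is every member of $\Pois(3,3)$ an affine semiclassical limit? For general $n$ and $d$, which components of $\Pois(n,d)$ have a purely formal very general member?
\end{question}

Finite generation enters our argument only through Proposition \ref{pro.reduce}. We do not know whether this loses information.

\begin{question}
Does the converse of Proposition \ref{pro.reduce} hold? As a test case, is a very general logarithmic bracket as in Theorem \ref{thmC}(2) purely formal when all the $\lambda_i$ are rational?
\end{question}

\end{document}
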